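\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{Main}{Theorem \ref{main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[Theorem]{Remark}
\newtheorem{conv}[Theorem]{Convention}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\LL}{\mathbb L}
\newcommand{\KK}{\mathbb K}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{\bf On the existence of lim Cohen-Macaulay sequences over rings with Cohen-Macaulay generic fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}
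\maketitle

\begin{abstract}
\noindent Let $R$ be a complete local domain of mixed characteristic $p$. The examples of Anghel and Chindea in which $R$ has no lim Cohen-Macaulay sequence inherit this failure from a local ring of $R[1/p]$. We show that the generic fibre is not the only obstruction. For every $p$ there is a four-dimensional $R$ that is Gorenstein on its punctured spectrum and has no lim Cohen-Macaulay sequence. It is a complete intersection at all non-maximal primes but one. One exceptional prime is needed: if $R[1/p]$ is locally a complete intersection and the residue field is $F$-finite, we prove in every dimension that $R$ has a lim Cohen-Macaulay sequence of module-finite algebras.\\
\textbf{Classification Codes}: 13C14, 13D22, 13B22, 13H10, 14J29.
\end{abstract}

\section{Introduction}
Lim Cohen-Macaulay sequences (\ref{notation}) were introduced by Bhatt, Hochster and Ma \cite{BHM} as an asymptotic substitute for maximal Cohen-Macaulay (MCM) modules. The Frobenius map supplies them over $F$-finite local rings of prime characteristic. It was conjectured that they exist over every complete local domain with algebraically closed residue field, see \cite[Conjecture 1.1]{IS}. Following the recent counterexamples to the existence of MCM modules \cite{OAI,Ch}, Anghel and Chindea \cite{AC} disproved this in equal characteristic zero and in mixed characteristic. Our aim is to determine whether the failure in mixed characteristic is always caused by characteristic zero.

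Let $R$ be a complete local domain of mixed characteristic $p$. The positive results in the literature ask for a Frobenius-like structure on $R$ itself. They cover rings with a lift of Frobenius, certain section rings \cite[Section 11]{BHM}, and rings with a perfectoid tower \cite{IS}. The negative results of \cite{AC} come from a prime of the generic fibre $R[1/p]$ at which there is already no lim Cohen-Macaulay sequence. This leaves the following question: \emph{does $R$ have a lim Cohen-Macaulay sequence whenever $R[1/p]$ is Cohen-Macaulay?} In the hierarchy of complete intersection, Gorenstein and Cohen-Macaulay rings, we find that the answer is yes for the first class and no for the other two.

\begin{Main}
Let $p$ be a prime integer.
\begin{enumerate}
\item Let $R$ be a complete local domain of mixed characteristic $p$ with $F$-finite residue field. If $R[1/p]$ is locally a complete intersection, then $R$ has a lim Cohen-Macaulay sequence of module-finite algebras.
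\item There is a four-dimensional complete local domain $R$ of mixed characteristic $p$, with residue field $\overline{\mathbb F}_p$, such that
\begin{enumerate}
\item $R[1/p]$ is normal and Gorenstein, with exactly one singular point;
\item $R_\fq$ is a complete intersection for every non-maximal prime $\fq$ containing $p$;
\item neither $R$ nor its normalization has a lim Cohen-Macaulay sequence.
\end{enumerate}
\end{enumerate}
\end{Main}

The method comes from Sridhar's work on biradical extensions \cite{Sr}, which builds on \cite{Ka}. There the ring of interest is compared with a complete intersection that has the same generic fibre. The equations are written in the form $f=h^p+pa$ in order to control the conductor. An MCM module is then found among the fractional ideals of the complete intersection, and its depth is computed in characteristic $p$. We iterate this procedure, using the expression $f=h^p+pa$ to enlarge the complete intersection. Each step shrinks the power of $p$ in the conductor and replaces the characteristic $p$ error term by its Frobenius pushforward. This gives (1). For (2) we apply the same construction to a ring that is not a complete intersection. It forces the reduction of every module to be a Frobenius pushforward, and we show that this is incompatible with the obstruction of \cite{AC} on a finite cover of the original ring.

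Adjoining roots of the variables, so that elements become $p$-th powers modulo $p$, is also used in \cite{KS}. The rings we obtain are finite stages of Roberts's root closure \cite{Ro}, and are related to Andr\'e's flatness lemma \cite{An} and its ind-syntomic form \cite{CS}. The estimate for Frobenius pushforwards is a simple case of \cite[Theorem 5.4]{BHM}. Part (2) relies on one theorem of the preprint \cite{AC}, recalled in \ref{AC}. Part (1) does not.

Section 2 fixes notation and describes the root construction. Section 3 proves \ref{main}(1). Its additional ingredient is that a locally complete intersection ring becomes a global one after a finite flat extension. Section 4 proves \ref{main}(2).

\section{Preliminaries}
Rings are commutative and Noetherian, and modules are finitely generated.

\begin{conv}\label{notation}
\leavevmode
\begin{enumerate}
\item Over a local ring, $\ell$ denotes length, $\nu$ the minimal number of generators and $\beta_i$ the $i$-th Betti number. In characteristic $p$, $F$ denotes the Frobenius map.
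\item For a system of parameters $\mathbf x$ and a module or complex $M$, let $h_i(\mathbf x;M)$ be the length of the $i$-th Koszul homology. Set $\delta(\mathbf x;M):=\sum_{i\geq1}h_i(\mathbf x;M)$.
\item A sequence $(M_j)$ of modules of maximal dimension is \textbf{lim Cohen-Macaulay} if $\delta(\mathbf x;M_j)=o(\nu(M_j))$.
\item For a finite type local complete intersection map $\Lambda\to\Lambda'$, we write $[\LL_{\Lambda'/\Lambda}]\in K_0(\Lambda')$ for the class of the cotangent complex. If $\Spec\Lambda'$ is cut out by an ideal $\mathcal I$ in a smooth $\Lambda$-scheme $Z$, this class is $[\Omega_{Z/\Lambda}\otimes\Lambda']-[\mathcal I/\mathcal I^2]$. It is additive under composition.
\end{enumerate}
\end{conv}

\begin{rem}\label{basic}
The lim Cohen-Macaulay condition does not depend on $\mathbf x$. Over a domain, it is equivalent to $\delta(\mathbf x;M_j)=o(\rank M_j)$, see \cite[Section 4]{BHM}. Hence a lim Cohen-Macaulay sequence over a module-finite extension domain of a complete local domain $R$ is also one over $R$. Since the multiplicity is the Euler characteristic of the Koszul complex, we have $h_0(\mathbf x;M)\leq e(\mathbf x;M)+\delta(\mathbf x;M)$.
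\end{rem}

\begin{Theorem}[{\cite[Theorem 5.1]{GLL}}]\label{GLL}
Let $Z\to\Spec\Lambda$ be projective, with a relatively very ample sheaf $\mathcal O(1)$. For all large $m$, there is a global section of $\mathcal O(m)$ whose zero scheme contains no positive-dimensional irreducible component of any fibre.
\end{Theorem}

\begin{conv}\label{hirz}
Let $\Sigma$ be the blow-up of $\mathbb P^2$ at $(1:0:0)$, $(0:1:0)$, $(0:0:1)$ and $(1:1:1)$. The six lines through pairs of these points and the four exceptional curves give a normal crossings divisor $D_1+\dots+D_{10}$ on $\Sigma$. For $s\geq2$, let $\rho:Y_s\to\Sigma$ be the normalization of $\Sigma$ in the field obtained by adjoining $s$-th roots of the ratios of the six linear forms. Over $\mathbb C$ this is the smooth Hirzebruch-Kummer surface of the complete quadrangle \cite{Hi}.

Let $\mathsf L$ be the total transform of one of the six lines and $\mathsf E$ the sum of the exceptional curves. Set $H:=s^{-1}\rho^*(3\mathsf L-\mathsf E)$. Then $sH\sim-\rho^*K_\Sigma$ is ample, and $K_{Y_s}\sim(s-2)H$ by the Hurwitz formula.
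\end{conv}

\begin{Theorem}[{\cite[Theorem 1.3 and the discussion following it]{AC}}]\label{AC}
For $s\geq9$, the completion at the vertex of the complex section ring $\bigoplus_{i\geq0}H^0(Y_s,iH)$ has no lim Cohen-Macaulay sequence.
\end{Theorem}

\begin{conv}\label{root}
Let $T$ be a $p$-torsion-free complete local ring with $F$-finite residue field $k$ of characteristic $p$. Fix $\tau\in T$ with $\tau^{p^j}=p$ for some $j\geq0$. For $\gamma\in p^{-j}\mathbb N$, write $p^\gamma$ for $\tau^{\gamma p^j}$. Choose a Cohen ring $V$ of $k$ and a presentation
\[T=Q/I,\qquad Q=V[\tau][[X_1,\dots,X_N]],\]
where $V[\tau]$ stands for the discrete valuation ring $V[t]/(t^{p^j}-p)$.

Let $q=p^n$. Form $Q'$ by adjoining to $Q$ the $q$-th roots of $\tau$, of the $X_i$, and of lifts to $V$ of a $p$-basis of $k$. Then $Q'$ is regular local and finite free over $Q$. Set $\pi:=p^{1/q}\in Q'$. Raising to the $q$-th power gives an isomorphism
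\[\Phi:Q'/\pi Q'\longrightarrow Q/pQ\subseteq Q'/pQ'.\]
Let $J\subseteq Q'$ be the ideal containing $\pi$ that corresponds to $(I,p)/pQ$ under $\Phi$. The image $T'$ of $Q'[J/\pi]$ in $(Q'/IQ')[1/p]$ is called a \textbf{$q$-root extension} of $T$. When we iterate, $\tau^{1/q}$ takes the place of $\tau$.
\end{conv}

\begin{Lemma}\label{rootlemma}
With the notation of \ref{root}, the following hold.
\begin{enumerate}
\item $T'$ is a $p$-torsion-free local module-finite extension of $T$. The ring $T'[1/p]=T[1/p]\otimes_QQ'$ is free over $T[1/p]$.
\item There is a finite homomorphism $\psi:T/pT\to T'/\pi T'$ with $\psi(\tau)=\tau^{1/q}$, such that $b^q\equiv a\bmod pT'$ whenever $b$ lifts $\psi(a)$. In particular, the natural map $T/pT\to T'/\pi T'$ is $\psi\circ F^n$.
\item Let $\fq\ni p$ be a prime such that $T_\fq$ is a complete intersection. Then $T'_\fq$ is a complete intersection local ring, and $(T'/\pi T')_\fq$ is free over $(T/pT)_\fq$ via $\psi$.
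\end{enumerate}
\end{Lemma}
\begin{proof}
If $h\in J$, then $h^q\in(I,p)Q'$, so $(h/\pi)^q$ lies in the image of $Q'$. Thus $T'$ is finite over $Q'$, and $T'/\pi T'$ is purely inseparable over the image of $Q'$. This gives (1).

Since $JT'=\pi T'$, we may define $\psi$ as the composite $T/pT\simeq Q'/J\to T'/\pi T'$, where the first map is induced by $\Phi^{-1}$. The congruence in (2) holds for lifts coming from $Q'$. It holds for all lifts because $(b+\pi t)^q\equiv b^q\bmod p$. The map $\psi$ is finite because $\psi\circ F^n$ is.

For (3), localize at the preimage of $\fq$ in $Q$. The ring $Q'_\fq$ is still local. Write $I_\fq=(f_1,\dots,f_c)$ with $f_i\in I$ forming a regular sequence, and write
\[f_i=h_i^q+pa_i\qquad\text{with }h_i,a_i\in Q'.\]
Then $J_\fq=(\pi,h_1,\dots,h_c)$. Consider the finite local $Q'_\fq$-algebra
\[\widetilde T:=Q'_\fq[Y_1,\dots,Y_c]/(\pi Y_i-h_i,\ Y_i^q+a_i\ :\ 1\leq i\leq c).\]
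The ring $\widetilde T/\pi\widetilde T=(Q'/J)_\fq[Y]/(Y_i^q+a_i)$ is free over $(Q'/J)_\fq\simeq(T/pT)_\fq$. Its dimension is therefore $\dim Q_\fq-c-1$. Hence $\pi$ and the $2c$ relations form a regular sequence in a regular local ring of dimension $\dim Q_\fq+c$. So $\widetilde T$ is a $p$-torsion-free complete intersection.

After inverting $p$, the relations read $Y_i=h_i/\pi$ and $f_i=0$. Thus $\widetilde T$ embeds in $(Q'/IQ')_\fq[1/p]$, with image $T'_\fq$.
\end{proof}

\section{Complete intersection generic fibres}
In this section we prove \ref{main}(1). We fix $S=V[[x_2,\dots,x_d]]$, where $V$ is a Cohen ring with $F$-finite residue field, and set $\overline S:=S/pS$.

We first remove the $K$-theoretic obstruction to being a global complete intersection. The following statement refines the finite splitting principle of \cite{GLL}. For the role of the class $[\LL]$, compare \cite[Section 2.1]{EH}.

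\begin{Proposition}\label{cotangent}
Let $\Lambda$ be a ring and $P$ a projective $\Lambda$-module of constant rank $c$. There is a finite, faithfully flat, local complete intersection $\Lambda$-algebra $\Lambda'$ with $[\LL_{\Lambda'/\Lambda}]=[P\otimes\Lambda']-c$.
\end{Proposition}
\begin{proof}
We split $P$ on a finite cover, and then correct the cotangent class by a nilpotent thickening.

\emph{Step 1.} Write $P\oplus P'=\Lambda^m$. Let $Z$ be the fibre product of the complete flag bundles of $P$ and $P'$. It is smooth and projective over $\Lambda$, say of relative dimension $g$. Let $\cL_1,\dots,\cL_m$ be the graded pieces of the two universal flags. By a \emph{monomial} we mean a line bundle $\cL_1^{a_1}\otimes\dots\otimes\cL_m^{a_m}$ with $a_i\in\mathbb Z$. Some monomial is relatively very ample, and $\Omega_{Z/\Lambda}$ has a filtration whose $g$ quotients are monomials.

Apply \ref{GLL} $g$ times in succession. At each stage the fibres are nonempty, equidimensional and Cohen-Macaulay. The chosen section is therefore a nonzerodivisor on every fibre, and its zero scheme is again flat. We arrive at a finite faithfully flat $\Spec\Lambda_1\subseteq Z$, cut out by a regular sequence of $g$ sections of monomials. Consequently
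\[\xi:=[P\otimes\Lambda_1]-c-[\LL_{\Lambda_1/\Lambda}]\in K_0(\Lambda_1)\]
is an integer combination of monomials whose coefficients sum to zero.

\emph{Step 2.} Let $\mathcal N\subseteq K_0(\Lambda_1)$ be the additive monoid generated by the classes $M-M^a$, where $M$ is a monomial and $a\geq1$. We claim that $\xi\in\mathcal N$.

On $\Spec\Lambda_1$ we have $\bigoplus\cL_i\simeq\Lambda_1^m$, so the $i$-th elementary symmetric function of the classes $\cL_1,\dots,\cL_m$ is $\binom mi$. Hence every symmetric Laurent polynomial in these classes equals its value at $(1,\dots,1)$. For a monomial $M$ and a permutation $w$ of the indices, let $M_w$ be the permuted monomial. We obtain
\[\sum_w(M_w-M_w^a)=0,\qquad\prod_w(x-M_w)=(x-1)^{m!}\ \text{ in }K_0(\Lambda_1)[x].\]
The first identity shows that $\mathcal N$ is a group. Setting $x=M$ in the second gives $(M-1)^{m!}=0$. Therefore
\[1-M=\sum_{a\geq1}(-1)^{a+1}\binom{m!}{a}(M^a-M)\in\mathcal N.\]
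Since $\xi$ is an integer combination of classes $1-M$, the claim follows.

\emph{Step 3.} Write $\xi=\sum_i(M_i-M_i^{a_i})$, and let $\Lambda'$ be the tensor product over $\Lambda_1$ of the algebras $\Sym(M_i)/(M_i^{a_i})$. This is a finite faithfully flat local complete intersection over $\Lambda_1$. In the smooth algebra $\Sym(\bigoplus M_i)$, the module of differentials is extended from $\bigoplus M_i$, and the conormal module of $\Lambda'$ is extended from $\bigoplus M_i^{a_i}$. So $[\LL_{\Lambda'/\Lambda_1}]$ is the image of $\xi$, and additivity finishes the proof.
\end{proof}

\begin{Lemma}\label{CI}
Let $R$ be a module-finite extension domain of $S$ such that $R[1/p]$ is locally a complete intersection. Then there exist a complete intersection local ring $T$, finite free over $S$, a nonzero idempotent $e\in T[1/p]$, and an $S$-algebra map $R\to eT$.
\end{Lemma}
\begin{proof}
Write $\Lambda:=R[1/p]=S[1/p][X_1,\dots,X_c]/I$. Then $P:=I/I^2$ is projective of rank $c$, and $[\LL_{\Lambda/S[1/p]}]=c-[P]$. The algebra $\Lambda'$ given by \ref{cotangent} therefore satisfies $[\LL_{\Lambda'/S[1/p]}]=0$.

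Choose a finite $S$-subalgebra $R_1=S[Y_1,\dots,Y_s]/\mathfrak b$ of $\Lambda'$ that contains $R$ and has $R_1[1/p]=\Lambda'$. The projective module $(\mathfrak b/\mathfrak b^2)[1/p]$ has class $s$ in $K_0(\Lambda')$. After adding variables that map to zero, we may assume that it is free. Choose $u_1,\dots,u_s\in\mathfrak b$ giving a basis.

Since $R_1$ is integral over $S$, there are monic polynomials $g_i\in S[Y_i]\cap\mathfrak b$. Choose $m\geq2$ larger than the total degree of every $u_i$, and set
\[\widetilde T:=S[Y_1,\dots,Y_s]/(g_1^m+u_1,\dots,g_s^m+u_s).\]
The leading form of the $i$-th relation is a power of $Y_i$, so $\widetilde T$ is finite over $S$. Its local factors are thus complete intersections of dimension $d$, and they are free over $S$.

The relations generate $\mathfrak b$ modulo $\mathfrak b^2$ after inverting $p$. So the ideal $\mathfrak b\widetilde T[1/p]$ equals its square, and it is generated by an idempotent $1-\tilde e$. Then $\tilde e\widetilde T\simeq R_1$. Take for $T$ a local factor of $\widetilde T$ on which $\tilde e$ is nonzero.
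\end{proof}

\begin{Proposition}\label{conductor}
Let $T$ be a complete intersection local ring that is finite free over $S$, and let $C\subseteq T[1/p]$ be a module-finite $T$-subalgebra. There are module-finite $C$-algebras $C_n\neq0$, with $C_n[1/p]$ nonzero and free over $T[1/p]$, such that
\[\sum_{i\geq1}\beta_i^S(C_n)\leq c\,p^{-n}\rank_SC_n\]
for a constant $c$ independent of $n$.
\end{Proposition}
\begin{proof}
The proof has three steps.
\begin{enumerate}
\item We enlarge $T$ until the conductor of $C$ contains a small power of $p$.
\item We transport $C$, viewed as a fractional ideal, along $\psi$.
\item We compare the Betti numbers before and after this transport.
\end{enumerate}
Throughout, $T'$ is a $p$-root extension of $T$ and $\pi=p^{1/p}$. By \ref{rootlemma}, $T'$ is again a complete intersection local ring, finite free over $S$, and $T'[1/p]$ is free over $T[1/p]$. We start with $\tau=p$.

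\emph{Step 1.} Suppose that $p^\gamma C\subseteq T$ with $\gamma>0$, and put $\epsilon:=\min\{1,(p-1)\gamma\}$. For $y\in C$, the element $a:=p^\gamma y\in T$ satisfies
\[a^p=p^{(p-1)\gamma}\cdot p^\gamma y^p\in p^\epsilon T.\]
The image of $a$ in $T'/\pi T'$ is $\psi(a^p)$, which is a multiple of $p^{\epsilon/p}$. Since $\epsilon\leq1$, we get $a\in p^{\epsilon/p}T'$. Hence $p^{\gamma-\epsilon/p}\,T'C\subseteq T'$.

So passing from $(T,C)$ to $(T',T'C)$ either lowers $\gamma$ by $1/p$ or divides it by $p$. After finitely many steps, we may assume that $0<\gamma\leq1/2$.

\emph{Step 2.} Set $\fa:=p^\gamma C$. This is an ideal of $T$ with $p^\gamma\in\fa$ and $\fa^2\subseteq p^\gamma\fa$. Let $\fa'\subseteq T'$ be the preimage of the ideal of $T'/\pi T'$ generated by $\psi(\fa/pT)$. Applying $\psi$, we find
\[p^{\gamma/p}\in\fa',\qquad(\fa')^2\subseteq p^{\gamma/p}\fa'+\pi T'.\]
As $2\gamma\leq1$, we have $\pi\in p^{2\gamma/p}T'\subseteq p^{\gamma/p}\fa'$. Therefore $C':=p^{-\gamma/p}\fa'$ is a ring containing $T'$.

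It also contains $C$. Indeed, let $a\in\fa$ and let $b\in\fa'$ lift $\psi(a)$. Then $a=b^p+pt$ with $t\in T'$, so
\[p^{-\gamma}a=(p^{-\gamma/p}b)^p+p^{1-\gamma}t\in C'.\]
The triple $(T',C',\gamma/p)$ satisfies the same hypotheses as $(T,C,\gamma)$. Iterating gives rings $T_n\subseteq C_n$, with $C_n$ isomorphic to an ideal $\fa_n\ni p$ of $T_n$.

\emph{Step 3.} Let $\theta$ be the rank of the free $\overline S$-module $F_*\overline S$, and let $\mu$ be the rank of $T'/\pi T'$ over $T/pT$ via $\psi$. The ring $S$ acts on $T'/\pi T'$ through $\psi\circ F$. So, as $\overline S$-modules,
\[T'/\pi T'\simeq F_*(T/pT)^{\oplus\mu},\qquad T'/\fa'\simeq F_*(T/\fa)^{\oplus\mu}.\]
Since $T'/pT'$ is filtered by $p$ copies of $T'/\pi T'$, the first isomorphism gives
\[\rank_ST'=p\mu\theta\rank_ST.\]
For an $\overline S$-module $N$, write $b(N):=\sum_i\beta_i^{\overline S}(N)$. Applying $F_*$ to a free resolution shows that $b(F_*N)\leq\theta\,b(N)$. So the second isomorphism gives
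\[b(T'/\fa')\leq\mu\theta\,b(T/\fa).\]
Thus $b(T_n/\fa_n)/\rank_ST_n$ drops by a factor of at least $p$ at each step. Finally, $T_n$ is $S$-free and $C_n\simeq\fa_n$, so
\[\sum_{i\geq1}\beta_i^S(C_n)\leq\sum_i\beta_i^S(T_n/\fa_n)=2\,b(T_n/\fa_n).\qedhere\]
\end{proof}

\begin{Proposition}\label{existence}
Let $R$ be a complete local domain of mixed characteristic $p$ with $F$-finite residue field. If $R[1/p]$ is locally a complete intersection, then $R$ has a lim Cohen-Macaulay sequence of module-finite algebras.
\end{Proposition}
\begin{proof}
By Cohen's theorem, $R$ is finite over a ring $S$ as above with the same residue field. Take $T$ and $e$ from \ref{CI}, and apply \ref{conductor} to $C:=T[e]$.

The ring $eC_n$ is a module-finite $eT$-algebra, hence a module-finite $R$-algebra. It is an $S$-direct summand of $C_n$. Since $C_n[1/p]$ is free over $T[1/p]$, the ratio $\rank_S(eC_n)/\rank_SC_n$ is a positive constant. Therefore
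\[\delta(p,x_2,\dots,x_d;\,eC_n)=\sum_{i\geq1}\beta_i^S(eC_n)=O(p^{-n})\cdot\rank_R(eC_n).\qedhere\]
\end{proof}

\section{Gorenstein generic fibres}
In this section we construct the ring in \ref{main}(2). It is a root extension of the canonical ring $A$ of an arithmetic family of surfaces. The cone $B$ of \ref{AC} covers $A$ and is \'etale away from the vertex. We will show that lim Cohen-Macaulay sequences over all the root extensions of $A$ would produce one over $B$.

We begin with some length estimates. Complexes are indexed cohomologically.

\begin{Lemma}\label{estimates}
Let $(\Lambda,\kappa)$ be a local ring with a system of parameters $\mathbf z=z_1,z_2,z_3$, and let $K$ be the Koszul complex on $\mathbf z$, placed in degrees $0,\dots,3$. Let $Z$ be a complex with finitely generated cohomology in degrees $\leq0$. Let $L$ be a module that is locally free on the punctured spectrum.

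There are constants $c(Z)$ and $c(L)$ such that every complex $N$ with finitely generated cohomology in degrees $-1$ and $0$ satisfies:
\begin{enumerate}
\item $\sum_{i\leq2}\ell\Ext^i(Z,K\otimes N)\leq c(Z)\,\delta(\mathbf z;N)$.
\item If the cohomology modules of $Z$ have finite length, then $\ell\Ext^2(Z,N)\leq c(Z)\,\delta(\mathbf z;N)$.
\item $\ell\Ext^1(L,N)\leq c(L)\,\bigl(h_0(\mathbf z;N)+\delta(\mathbf z;N)\bigr)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The cohomology of $K\otimes N$ lies in degrees $-1,\dots,3$, and the part in degrees $\leq2$ has total length $\delta(\mathbf z;N)$. Let $G_\bullet$ be a free resolution of $Z$ with finitely generated terms $G_a$, $a\geq0$. Then
\[\ell\Ext^i(Z,K\otimes N)\leq\sum_{a\geq0}\rank(G_a)\,\ell H^{i-a}(K\otimes N),\]
which gives the assertion.

(2) Since $\mathbf z$ kills $\kappa$, the module $\Ext^i(\kappa,N)$ is a direct summand of $\Ext^i(\kappa,K\otimes N)$. For $i\leq2$ its length is thus bounded by (1). Now use
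\[\ell\Ext^2(Z,N)\leq\sum_{a=0}^3\ell H^{-a}(Z)\cdot\ell\Ext^{2-a}(\kappa,N).\]

(3) Let $\Omega L$ be a first syzygy of $L$. Choose $t$ such that each $z_a^t$ kills the finite length module $\Ext^1(L,\Omega L)$. Multiplication by $z_a^t$ on $L$ then factors through a free module. So it kills $\Ext^1(L,N')$ for every complex $N'$ with $H^1(N')=0$.

Put $N_0:=N$, and let $N_a$ be the cone of $z_a^t$ on $N_{a-1}$. Each map $\Ext^1(L,N_{a-1})\to\Ext^1(L,N_a)$ is injective. The cohomology of $N_3$ lies in degrees $-4,\dots,0$ and has total length at most $t^3(h_0(\mathbf z;N)+\delta(\mathbf z;N))$. So we may take $c(L)=t^3(\beta_1(L)+\dots+\beta_5(L))$.
\end{proof}

Put $W:=W(\overline{\mathbb F}_p)$ and $\KK:=W[1/p]$, and fix an embedding $\KK\subseteq\mathbb C$. Choose a prime $s>90$ with $s\equiv1\bmod p$, so that $p\nmid s(s-2)$. Carrying out \ref{hirz} over $W$ gives $\rho:\mathcal Y\to\Sigma$ and a divisor $H$ on $\mathcal Y$, with $\mathcal Y_{\mathbb C}=Y_s$. For $s=5$, quotients of the kind in the next lemma appear in \cite{BC}.

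\begin{Lemma}\label{surface}
The scheme $\mathcal Y$ is smooth and projective over $W$. It has a finite \'etale quotient $\mathcal Y\to\mathcal X$ with $H^1(\mathcal X_\KK,\mathcal O)=0$.
\end{Lemma}
\begin{proof}
The Galois group of $\rho$ is $\Gamma_0=\mathbb F_s^6/\langle(1,\dots,1)\rangle$. The inertia group of $D_i$ is generated by a vector $v_i$. For a line, $v_i$ is the corresponding basis vector. For an exceptional curve, it is the sum of the basis vectors of the three lines through the point. These ten vectors of zeros and ones are non-constant, and no two are equal or complementary. Hence they are pairwise linearly independent in $\Gamma_0$.

It follows that, \'etale locally, $\mathcal Y$ is obtained by taking $s$-th roots of the equations of the at most two $D_i$ through a point. So $\mathcal Y$ is smooth over $W$, and every inertia group is generated by at most two of the $v_i$.

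For $\phi\in\Hom(\Gamma_0,\mathbb F_s^2)$, the product of the $45$ determinants $\det(\phi v_i,\phi v_j)$ is a nonzero polynomial in $\phi$ of degree $90<s$. Choose $\phi$ at which it does not vanish. Then $\ker\phi$ meets every inertia group trivially, so $\mathcal Y\to\mathcal X:=\mathcal Y/\ker\phi$ is \'etale.

It remains to show that $H^1(\mathcal X_{\mathbb C},\mathbb C)=0$. Decompose this space under the characters $\chi$ of $\mathbb F_s^2$. The trivial character contributes $H^1(\Sigma_{\mathbb C},\mathbb C)=0$. A nontrivial $\chi$ contributes $H^1_c(U_\chi,\mathcal F_\chi)$. Here $U_\chi$ is the complement of those $D_i$ with $\chi(\phi v_i)\neq1$, and $\mathcal F_\chi$ is a rank one local system on it.

By the choice of $\phi$, at least nine of the $D_i$ are removed. The ten curves are the union of two pentagons, each an anticanonical and hence ample divisor. One of the pentagons is removed entirely, so $U_\chi$ is a smooth affine surface. Its $H^1_c$ vanishes by Artin vanishing and Poincar\'e duality.
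\end{proof}

\begin{conv}\label{cones}
Consider the graded $W$-algebras
\[A_\bullet:=\bigoplus_{i\geq0}H^0(\mathcal X,\omega_{\mathcal X/W}^i)\ \subseteq\ B_\bullet:=\bigoplus_{i\geq0}H^0(\mathcal Y,iH),\]
where the inclusion comes from $\omega_{\mathcal Y/W}\simeq\mathcal O((s-2)H)$. Let $A\subseteq B$ be their completions at the homogeneous maximal ideals. This is a finite extension of four-dimensional normal local domains. Let $\fp\subset A$ be the prime generated by the elements of positive degree, so that $A/\fp=W$. Set $U:=\Spec A\setminus V(\fp)$. The completion maps are regular, and we have the following.
\begin{enumerate}
\item $U$ is regular and $B$ is \'etale over $U$. Indeed, the punctured cones are $\mathbb G_m$-torsors over $\mathcal X$ and $\mathcal Y$, the map $\mathcal Y\to\mathcal X$ is \'etale, and $p\nmid s-2$.
\item $A[1/p]$ is Gorenstein. By \ref{surface}, Serre duality and Kodaira vanishing, we have $H^1(\mathcal X_\KK,\omega^i)=0$ for all $i\in\mathbb Z$. So $A_\bullet[1/p]$ is Cohen-Macaulay, and its canonical module is $A_\bullet[1/p](1)$.
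\item $B_\fp$ is local and has no lim Cohen-Macaulay sequence. Its completion is the completed section ring over $\KK$. It thus has a flat local map to the ring in \ref{AC}, under which the maximal ideal extends to the maximal ideal. Base change along this map preserves lengths and ranks.
\end{enumerate}

Choose $W$-algebra generators $a_1,\dots,a_N$ of $A_\bullet$ that lie in $\fp$. Change them by a general element of $\mathrm{GL}_N(W)$. By Bertini's theorem, we may then assume that at each point of $U[1/p]$, those $a_i$ that vanish are part of a regular system of parameters.

For $q=p^n$, let $R_n$ be the $q$-root extension of $A$ defined by $\tau=p$ and the presentation $X_i\mapsto a_i$. Finally, choose homogeneous $\mathbf z=z_1,z_2,z_3\in\fp$ such that $p,\mathbf z$ is a system of parameters of $A$. Then $A$ is finite over $S:=W[[\mathbf z]]$, and $\fp$ is the radical of $\mathbf zA$.
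\end{conv}

\begin{Lemma}\label{Rn}
$R_n$ is a four-dimensional complete local domain with residue field $\overline{\mathbb F}_p$. The ring $R_n[1/p]$ is normal and Gorenstein, and it is regular away from a single prime. If $\fq\ni p$ is a non-maximal prime of $R_n$, then $(R_n)_\fq$ is a complete intersection.
\end{Lemma}
\begin{proof}
By \ref{rootlemma}(1),
\[R_n[1/p]=A[1/p][\pi,y_1,\dots,y_N]/(\pi^q-p,\ y_i^q-a_i).\]
This ring is Gorenstein by \ref{cones}(2). It is regular over $U$ by the choice of the $a_i$. Its fibre over $\fp$ is the local ring $\KK(\pi)[y]/(y_1^q,\dots,y_N^q)$, so exactly one prime lies over $\fp$. That prime has height three, so Serre's criterion shows that $R_n[1/p]$ is a product of normal domains. Each factor is finite flat over $A[1/p]$ and so has a prime over $\fp$. There is therefore only one factor, and $R_n$ is a domain.

A non-maximal prime containing $p$ lies over a point of $U$, where $A$ is regular. The last assertion now follows from \ref{rootlemma}(3).
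\end{proof}

The next proposition is the main step. The point is that the constant $c$ does not depend on $n$.

\begin{Proposition}\label{forcing}
There is a constant $c$ with the following property. If $n\geq1$ and $(M_j)$ is a lim Cohen-Macaulay sequence over $R_n$, then
\[\limsup_{j\to\infty}\frac{\ell\bigl(\Ext^1_A(B,M_j)_\fp\bigr)}{\rank_SM_j}\leq c\,p^{-3n}.\]
\end{Proposition}
\begin{proof}
Write $R=R_n$, $q=p^n$, $\overline A=A/pA$ and $\overline B=B/pB$. Let $M$ be an $R$-module and $r:=\rank_SM$. All residue fields of $A$, $R$ and $S$ equal $\overline{\mathbb F}_p$, so lengths may be computed over any of these rings, and also through $\psi$.

\emph{Step 1.} Let $\tilde z_i\in R$ lift $\psi(z_i)$. By \ref{rootlemma}(2), $(\pi^q,\tilde z_1^q,\tilde z_2^q,\tilde z_3^q)=(p,\mathbf z)R$. So $\pi,\tilde{\mathbf z}$ is a system of parameters of $R$, and $e(\pi,\tilde{\mathbf z};M)=q^{-4}r$. Put $\delta:=\delta(\pi,\tilde{\mathbf z};M)$.

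Let $N'$ be the complex $M\otimes^{\mathbf L}_RR/\pi R$. Let $N$ be the same complex, regarded over $\overline A$ through $\psi$. Its cohomology is finitely generated and lies in degrees $-1$ and $0$. We have $h_i(\mathbf z;N)=h_i(\pi,\tilde{\mathbf z};M)$ for all $i$. Hence, by \ref{basic},
\begin{equation}\label{small}
\delta(\mathbf z;N)=\delta,\qquad h_0(\mathbf z;N)\leq q^{-4}r+\delta.
\end{equation}

\emph{Step 2.} Let $P$ be a minimal free resolution of $B$ over $A$. Then $\overline P:=P/pP$ resolves $\overline B$ over $\overline A$. The ring $A$ acts on $N'$ through $\psi\circ F^n$. Therefore
\[\Hom_A(P,N')=\Hom_{\overline A}(F^{n*}\overline P,N).\]
The triangle $M\xrightarrow{\pi}M\to N'$ now gives an injection
\begin{equation}\label{inject}
\Ext^1_A(B,M)/\pi\Ext^1_A(B,M)\hookrightarrow\Ext^1_{\overline A}(F^{n*}\overline P,N).
\end{equation}

\emph{Step 3.} Consider the composite $F^{n*}\overline P\to F^{n*}\overline B\to\overline B$, where the second map is the relative Frobenius $a\otimes b\mapsto ab^q$. Let $Z_n$ be its cone. On the punctured spectrum of $\overline A$, the algebra $\overline B$ is \'etale. So both maps are quasi-isomorphisms there. Thus the cohomology modules of $Z_n$ have finite length and lie in degrees $\leq0$. We have an exact sequence
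\[\Ext^1_{\overline A}(\overline B,N)\longrightarrow\Ext^1_{\overline A}(F^{n*}\overline P,N)\longrightarrow\Ext^2_{\overline A}(Z_n,N).\]
By \ref{estimates}(2), \ref{estimates}(3) and (\ref{small}), the middle term has length at most
\[c(\overline B)\,(q^{-4}r+2\delta)+c(Z_n)\,\delta.\]

\emph{Step 4.} The $R$-module $E:=\Ext^1_A(B,M)$ is supported over $V(\fp)$, so it is finitely generated over $W$. Hence
\[\ell(E_\fp)=\dim_\KK E[1/p]\leq\ell(E/pE)\leq q\,\ell(E/\pi E).\]
Together with (\ref{inject}) and Step 3, this gives
\[\ell(E_\fp)\leq c(\overline B)\,q^{-3}r+q\bigl(2c(\overline B)+c(Z_n)\bigr)\delta.\]
Along a lim Cohen-Macaulay sequence, $n$ is fixed and $\delta=o(r)$. So $c:=c(\overline B)$ has the required property.
\end{proof}

\begin{Theorem}\label{main}
Let $p$ be a prime integer.
\begin{enumerate}
\item Let $R$ be a complete local domain of mixed characteristic $p$ with $F$-finite residue field. If $R[1/p]$ is locally a complete intersection, then $R$ has a lim Cohen-Macaulay sequence of module-finite algebras.
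\item There is a four-dimensional complete local domain $R$ of mixed characteristic $p$, with residue field $\overline{\mathbb F}_p$, such that
\begin{enumerate}
\item $R[1/p]$ is normal and Gorenstein, with exactly one singular point;
\item $R_\fq$ is a complete intersection for every non-maximal prime $\fq$ containing $p$;
\item neither $R$ nor its normalization has a lim Cohen-Macaulay sequence.
\end{enumerate}
\end{enumerate}
\end{Theorem}
\begin{proof}
Part (1) is \ref{existence}. For (2), we show that $R_n$ has no lim Cohen-Macaulay sequence when $n\gg0$. This suffices. Indeed, \ref{basic} then gives the same for the normalization, and \ref{Rn} gives (a) and (b). The exceptional prime in \ref{Rn} must be singular, by part (1).

Suppose that $(M_j)$ is a lim Cohen-Macaulay sequence over $R_n$. Write $M=M_j$ and $r=\rank_SM$. The Koszul homology module $H_i(\mathbf z;M)$ is finitely generated over $W$, and its reduction modulo $p$ embeds in $H_i(p,\mathbf z;M)$. Hence
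\begin{equation}\label{generic}
\delta(\mathbf z;M_\fp)\leq\delta(p,\mathbf z;M)=o(r).
\end{equation}

Consider the $B_\fp$-module and the complex
\[M^\dagger:=\Hom_A(B,M)_\fp,\qquad G:=\RHom_{A_\fp}(B_\fp,M_\fp).\]
The rank of $M^\dagger$ over $B_\fp$ is $\rank_AM=r/\rank_SA$. Let $K$ be the Koszul complex of \ref{estimates} over the three-dimensional ring $A_\fp$. Tensor the truncation triangle $M^\dagger\to G\to G^{\geq1}$ with $K$ to obtain exact sequences
\[H^{i-1}(K\otimes G^{\geq1})\longrightarrow H^i(K\otimes M^\dagger)\longrightarrow\Ext^i_{A_\fp}(B_\fp,K\otimes M_\fp).\]
The left term vanishes for $i\leq1$. For $i=2$, it is a submodule of $\Ext^1_A(B,M)_\fp$. Summing over $i\leq2$ and using \ref{estimates}(1), we get
\[\delta(\mathbf z;M^\dagger)\leq\ell\bigl(\Ext^1_A(B,M)_\fp\bigr)+c(B_\fp)\,\delta(\mathbf z;M_\fp).\]
By \ref{forcing} and (\ref{generic}), for $j\gg0$ we have
\[\delta(\mathbf z;M^\dagger)\leq(c+1)\,p^{-3n}\,\rank_SA\cdot\rank_{B_\fp}M^\dagger.\]

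If this happened for infinitely many $n$, we could choose one such module $M^\dagger$ for each of them. These modules would form a lim Cohen-Macaulay sequence over $B_\fp$, contradicting \ref{cones}(3).
\end{proof}

\begin{rem}
Let $R$ be as in \ref{main}(2). It is Gorenstein on its punctured spectrum, so its local cohomology modules below the top degree have finite length. It has no MCM module, since a constant sequence would be lim Cohen-Macaulay.

The obstruction is confined to the closed point for the normalization $\overline R$ as well. If $p\notin\fq$, then $\overline R_\fq$ is Gorenstein. If $\fq\ni p$ is not maximal, then the completion of $\overline R_\fq$ is a normal domain with regular generic fibre and $F$-finite residue field. It has a lim Cohen-Macaulay sequence by \ref{main}(1).
\end{rem}

\begin{rem}
By \ref{basic}, the hypothesis in \ref{main}(1) need only hold for some module-finite extension domain of $R$. We do not claim that this weaker condition is necessary. The proof of \ref{main}(2) uses the smallness of each higher Koszul homology module. It therefore does not address the weakly lim Cohen-Macaulay condition of \cite{BHM}, which bounds only their alternating sum.
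\end{rem}

\end{document}
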